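\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Set}[Thm]{Set-up}
\newtheorem{Def}[Thm]{Definition}

\def\cit{{\mathbb C}}
\def\qit{{\mathbb Q}}
\def\zit{{\mathbb Z}}
\def\pit{{\mathbb P}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\X{{\mathcal X}}
\def\Y{{\mathcal Y}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}

\title[Counting non-divisible cycles]{Counting non-divisible cycles on products of very general elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Chow group modulo a prime $\ell$ of a product of three or more very general elliptic curves is known to be infinite. We determine how fast it grows: the curves of degree at most $D$ span a subspace of dimension $\exp(D^{3/2+o(1)})$. The lower bound $\exp(cD^{3/2})$ holds in every codimension in which the group is infinite, and one set of cycles works for all primes at once. The cycles are obtained by deforming rigid configurations of curves which imitate ruler constructions. The upper bound holds for curves on any smooth complex projective variety.
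\end{abstract}
\maketitle

\section{Introduction}
\noindent Schoen \cite{S1} found the first smooth complex projective varieties whose Chow group modulo a prime $\ell$ is infinite. Rosenschon and Srinivas \cite{RS} proved that the very general Abelian threefold has this property for large $\ell$, and Totaro \cite{T} proved it for all $\ell$. Diaz \cite{D} then showed that, for very general elliptic curves $E_1,\ldots,E_n$, the group $CH^d(E_1\times\dots\times E_n)/\ell$ is infinite for all $\ell$ and all $2\leq d\leq n-1$. More recent work concerns examples over $\overline{\qit}$; see Scavia \cite{Sc} and, for Griffiths groups, Shnidman and Sweeting \cite{SS}.

The cycles of bounded degree span a finite subgroup of the Chow group modulo $\ell$, so one can ask how fast this subgroup grows. For a smooth complex projective variety $X\subset\pit^M$, set
\[ h^d_\ell(X,D):=\dim_{\zit/\ell}\big\langle\, [Z]\in CH^d(X)/\ell \ : \ Z \text{ a subvariety of degree}\leq D\,\big\rangle. \]
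The theorem of Diaz says that $h^d_\ell(X,D)\to\infty$. Its proof, like those of \cite{RS} and \cite{T}, follows Nori \cite{N} in moving a single cycle by isogenies, and the number of isogenies grows only polynomially with their degree. The purpose of this paper is to show that the true growth is far faster, and to find its exponent.

\begin{Thm}\label{main} Let $E_1,\ldots,E_n$ be very general complex elliptic curves, $n\geq 3$, and fix a projective embedding of $X=E_1\times\dots\times E_n$. There are constants $c,c',D_0>0$ such that the following hold for all $D\geq D_0$ and all primes $\ell$.
\begin{enumerate}[label=(\alph*)]
\item\label{lower} For $2\leq d\leq n-1$, we have $h^d_\ell(X,D)\geq \exp(cD^{3/2})$. In fact, there are at least $\exp(cD^{3/2})$ effective cycles of codimension $d$ and degree $\leq D$ which are linearly independent modulo every prime.
\item\label{upper} For curves, we have $h^{n-1}_\ell(X,D)\leq \exp(c'D^{3/2}\log D)$.
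\end{enumerate}
In particular,
\[ \lim_{D\to\infty}\frac{\log\log h^{n-1}_\ell(X,D)}{\log D}=\frac32. \]
\end{Thm}

\noindent Algebraically trivial cycles form a divisible group, so they vanish modulo $\ell$. Part \ref{upper} is therefore a consequence of the following general result, and part \ref{lower} shows that its exponent cannot be lowered.

\begin{Thm}\label{chow} Let $X\subset \pit^M$ be any smooth complex projective variety. There is a constant $c'$ such that, for all $D\geq 2$, the Chow variety of effective $1$-cycles of degree $\leq D$ on $X$ has at most $\exp(c'D^{3/2}\log D)$ connected components.
\end{Thm}

\noindent For comparison, the standard estimate for the number of irreducible components of Chow varieties of curves is $\exp(O(D^2\log D))$; see \cite{K} I.3.28.

The essential case of \ref{lower} is $n=3$, and its proof runs as follows. We specialize $X$ to $E'\times E\times E$, where $E$ is constant and $E'$ is the Legendre curve over $\cit(\lambda)$. On this threefold we build a nodal curve, one component at a time, so that each new component is held in place by the earlier ones. Such a curve deforms to the very general product. One of its components is $\{P\}\times\Delta$, where $\Delta\subset E\times E$ is the diagonal, and the theorem of Bloch and Esnault shows that the class of the deformed curve modulo $\ell$ remembers $P$ modulo $\ell$. The other components act as a ruler construction for the point $P$. Among them are $k$ curves of bidegree $(k,k)$, each of which can be chosen in $2^{k^2/4}$ ways. So with total degree $O(k^2)$ we construct about $2^{k^3/4}$ independent points $P$. This is the source of the exponent $3/2$.

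Several of the ingredients are classical. Detecting a cycle on a decomposable Abelian threefold goes back to Ceresa \cite{Ce}. The deformation step is a case of the semiregularity principle of Bloch \cite{B} and Ran \cite{R}. Encoding arithmetic by incidences is the idea of von Staudt and Mn\"ev; see \cite{V} for its use in deformation theory.

The same cycles give the following consequences. The second uses Schoen's external product theorem \cite{S2}, as was done in \cite{RS}, \cite{T} and \cite{D}.

\begin{Cor}\label{cor} Let $X$ be as in Theorem \ref{main}.
\begin{enumerate}[label=(\alph*)]
\item The curves of degree $\leq D$ generate a group of rank $\exp(D^{3/2+o(1)})$ modulo algebraic equivalence.
\item For $3\leq d\leq n-1$ and every prime $\ell$, the elements of $CH^d(X)[\ell]$ which are differences of effective cycles of degree $\leq D$ span a space of dimension at least $\exp(cD^{3/2})$, for some $c>0$ and all large $D$.
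\item Theorem \ref{main} also holds, with $n=3$, for the very general Abelian threefold with a polarization of any given type.
\end{enumerate}
\end{Cor}

\begin{Rem} We have not been able to remove the factor $\log D$ between the two exponents, and we prove no upper bound for cycles of dimension $\geq 2$. We expect the lower bound to be the truth. It agrees with the growth which black hole entropy predicts for virtual counts of curves on Calabi-Yau threefolds \cite{KKV}.
\end{Rem}

\subsection*{Convention} Elliptic curves $E_1,\ldots,E_n$ are called ``very general'' if their $j$-invariants are algebraically independent over $\qit$. We write $G/\ell$ for $G\otimes\zit/\ell$. Cohomology with finite coefficients is \'etale cohomology.

\section{The Bloch-Esnault criterion}
\noindent Let $E_1,E_2,E_3$ be elliptic curves over a field $F$ of characteristic $0$, let $X$ be their product, and fix a prime $\ell$. Multiplication by $\ell$ on $E_i$ is an $E_i[\ell]$-torsor, whose pull-back to $X$ has a class $\kappa_i\in H^1(X,E_i[\ell])$. Set
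\[ M_\ell:=E_1[\ell]\otimes E_2[\ell]\otimes E_3[\ell](-1). \]
Cup product and the trace map of $X\to\operatorname{Spec}F$ give a homomorphism
\[ a:CH^2(X)\to H^1(F,M_\ell),\qquad a(\gamma)=\Tr_{X}\big(cl(\gamma)\cup\kappa_1\cup\kappa_2\cup\kappa_3\big). \]
This is a K\"unneth component of the Abel-Jacobi map modulo $\ell$. If $f:C\to X$ is a map from a proper curve, then
\begin{equation}\label{trace} a(f_*[C])=\Tr_C f^*(\kappa_1\cup\kappa_2\cup\kappa_3). \end{equation}
To compare $a$ with the Chow group over $\overline F$, we use the following case of \cite{BE} Theorem 1.2. Here $N^1$ denotes the subgroup of classes which vanish on a dense open set.

\begin{Thm}[Bloch-Esnault]\label{BE} Let $X$ be an Abelian threefold with good ordinary reduction over a finite extension $K$ of $\qit_\ell$. Then $N^1H^3(X_{\overline K},\zit/\ell)\neq H^3(X_{\overline K},\zit/\ell)$.
\end{Thm}

\begin{Prop}\label{criterion} Suppose that $j(E_1),j(E_2),j(E_3)$ are algebraically independent over $\qit$. Let $\gamma\in CH^2(X)$ be a cycle whose image in $CH^2(X_{\overline F})$ is divisible by $\ell$ modulo torsion. Then $a(\gamma)=0$.
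\end{Prop}
\begin{proof} Write $H^3(X_{\overline F},\zit/\ell)=W\oplus W'$, where $W=H^1\otimes H^1\otimes H^1$ and $W'$ is the sum of the other K\"unneth components. Each of the latter has a factor $H^2(E_{i,\overline F})$, so $W'\subset N^1H^3$. The group $N^1H^3$ is unchanged by extension of algebraically closed fields, and it is stable under monodromy. The monodromy contains $SL_2(\zit/\ell)^3$, which acts irreducibly on $W$. Moreover, we can embed the field generated by the $j$-invariants in an $\ell$-adic field in such a way that the three curves have good ordinary reduction. By Theorem \ref{BE}, we conclude that
\begin{equation}\label{None} N^1H^3(X_{\overline F},\zit/\ell)=W'. \end{equation}

Suppose first that $\gamma$ is divisible by $\ell$ over $\overline F$. Choose a divisor $Y\subset X$, defined over $F$, on which both $\gamma$ and this relation are supported. The class of $\gamma$ in $H^4_Y(X,\zit/\ell(2))$ then vanishes over $\overline F$. Hence it comes from
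\[ H^4\big(F,\tau_{\leq3}R\Gamma_Y(X_{\overline F},\zit/\ell(2))\big). \]
On this group, $a$ is induced by a map $\tau_{\leq3}R\Gamma_Y(X_{\overline F},\zit/\ell(2))\to M_\ell[-3]$ in the derived category of Galois modules. Such a map is determined by its effect on $H^3$, which is to pair classes supported on $Y$ with $W$. Since $W'$ is orthogonal to $W$, it is zero by (\ref{None}).

In general, let $\pi$ be the product of the three projectors $\Delta_{E_i}-E_i\times0-0\times E_i$. Since $\kappa_i$ is trivial at the origin, $\pi$ fixes $\kappa_1\cup\kappa_2\cup\kappa_3$, and so $a(\pi_*\gamma)=a(\gamma)$. By the Merkurjev-Suslin theorem (\cite{MS} \S18), Bloch's map embeds $CH^2(X_{\overline F})[\ell]$ in the image of $N^1H^3(X_{\overline F},\zit/\ell(2))$ in $H^3(X_{\overline F},\qit_\ell/\zit_\ell(2))$. This map commutes with correspondences, so (\ref{None}) shows that $\pi_*CH^2(X_{\overline F})$ has no $\ell$-torsion. Thus $\pi_*\gamma$ is divisible by $\ell$ over $\overline F$, and the first case applies to it.
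\end{proof}

\section{Rigid curves}
\noindent Let $X$ be an Abelian threefold over a field of characteristic $0$, and let $f:C\to X$ be an unramified map from a geometrically connected projective nodal curve. Thus each branch is immersed, and the two branches at a node have distinct tangent directions. We do not require $f$ to be injective. The normal bundle $N_f$ has rank $2$ and determinant $\omega_C$, so $\chi(N_f)=0$.

\begin{Def} We say that $f$ is {\em rigid} if the map $\Lie X\to H^0(C,N_f)$ given by translations is bijective.
\end{Def}

\begin{Lem}\label{deform} Let $(\X,\theta)$ be a polarized Abelian scheme of relative dimension $3$ over a smooth variety $S$ over a field $K_0$ of characteristic $0$, and let $o\in S(K_0)$. Let $f:C\to\X_o$ be rigid and defined over $K_0$, and suppose that the class of $f_*[C]$ is proportional to $\theta^2$. Then $f$ extends to a stable map over $\widehat{\cO}_{S,o}$.
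\end{Lem}
\begin{proof} It suffices to show that the stack of stable maps is smooth over $S$ at $f$, and we may check this over $\cit$. Let $T$ be the deformation space of $\X_o$ as a complex torus, which is smooth of dimension $9$. Let $\mathcal M\to T$ be the germ at $f$ of the space of maps. The tangent and obstruction spaces for $\mathcal M\to T$ are $H^0(N_f)$ and $H^1(N_f)$. Hence $\mathcal M$ embeds in $T\times\cit^3$ over $T$, and $\dim\mathcal M\geq 9+\chi(N_f)=9$.

The image of $\mathcal M$ lies in the set $T_\theta\subset T$ where $\theta^2$ remains a Hodge class. Under Poincar\'e duality, $\theta^2$ is proportional to the inverse of the alternating form $\theta$. So $T_\theta$ is the polarized deformation space, which is smooth of dimension $6$. By dimension, the reduction of $\mathcal M$ is all of $T_\theta\times\cit^3$. Therefore $\mathcal M\times_TT_\theta=T_\theta\times\cit^3$, and we conclude by pulling back to $S$.
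\end{proof}

\begin{Lem}\label{attach} Let $f:C\to X$ be rigid, and let $g:\Gamma\to X$ be an unramified map from a smooth connected projective curve. Let $f':C'\to X$ be an unramified map obtained by gluing $\Gamma$ to $C$ at smooth points $p_1,\ldots,p_r$. Consider the evaluation maps
\[ \varphi_i:H^0(\Gamma,N_g)\to \Lie X/(T_{p_i}C+T_{p_i}\Gamma), \]
whose targets are lines. If $(\varphi_1,\ldots,\varphi_r)$ is bijective, then $f'$ is rigid.
\end{Lem}
\begin{proof} We use the usual description of the normal bundle of a nodal curve (cf.\ \cite{GHS} Lemma 2.6). A section of $N_{f'}$ restricts to a section $s_\Gamma$ of $N_g$ with at most simple poles at the $p_i$, in the directions of $C$. It restricts similarly to a section $s_C$ of $N_f$. If $s_\Gamma$ has no pole at $p_i$, then neither has $s_C$, and the two agree in $\Lie X/(T_{p_i}C+T_{p_i}\Gamma)$.

For $s\in H^0(N_g)$, the product $s_\Gamma\wedge s$ is a meromorphic differential on $\Gamma$. In suitable trivializations, its residue at $p_i$ is the polar coefficient of $s_\Gamma$ times $\varphi_i(s)$. The residues sum to zero and the $\varphi_i(s)$ are arbitrary, so $s_\Gamma$ has no poles. After subtracting a translation we may then assume that $s_C=0$. Now $\varphi_i(s_\Gamma)=0$ for all $i$, so $s_\Gamma=0$.
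\end{proof}

\noindent By a {\em line} we mean a connected finite \'etale cover of a translate of an elliptic subgroup of $X$. We will use the lemma only in the following two ways.

\begin{Cor}\label{rules} A rigid curve remains rigid after either of the following operations.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} Attach a line at two nodes, in such a way that its direction and the directions of the two old branches span $\Lie X$.
\item\label{R2} Attach a smooth curve $\Gamma$ of genus $g$, immersed in a translate $B$ of an Abelian surface in $X$, at $g+1$ nodes of the following kind. At $g$ of them the old branches all have the same direction, transverse to $B$, and no non-zero section of $N_{\Gamma/B}=\omega_\Gamma$ vanishes at these $g$ points. At the last node the old branch is tangent to $B$ and not to $\Gamma$.
\end{enumerate}
\end{Cor}
\begin{proof} In \ref{R1}, the normal bundle is trivial. In \ref{R2}, the given transverse direction splits the normal bundle as $\omega_\Gamma\oplus\cO_\Gamma$. The first $g$ maps $\varphi_i$ evaluate the first summand, and the last evaluates the second.
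\end{proof}

\noindent Note that if no non-zero section of $\omega_\Gamma$ vanishes on a given set of points, then the same is true for some subset of exactly $g$ points.

\section{A recipe for exponential growth}
\begin{Set}\label{setup} Fix a transcendental $\lambda_0\in\cit$, and set $k_0=\qit(\lambda_0)$ and $K=\cit(\lambda)$. Let $E/k_0$ and $E'/K$ be the Legendre curves with parameters $\lambda_0$ and $\lambda$. On either curve, $x$ denotes the usual map to $\pit^1$, branched over $0,1,\infty$ and the parameter. Let $A=E\times E$, with coordinates $(y,z)$. Finally, let $k$ be a large even integer, and let $L=\cO_E(k\cdot 0)$. Implied constants do not depend on $k$.
\end{Set}

\subsection*{Curves through a grid}
\begin{Lem}\label{pool} There are an integer $m=O(\log k)$ with $m\geq 2$, a set $\Pi\subset A[2^m]$ of $O(k^2)$ points, and a set $\cP$ of smooth curves in $|L\boxtimes L|$ defined over $k_0(E[2^m])$, such that:
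\begin{enumerate}[label=(\alph*)]
\item $2^{k^2/4}\leq|\cP|\leq 2^{k^2}$, and no two curves of $\cP$ differ by a translation in $0\times E$;
\item\label{kill} for $\Lambda\in\cP$, no non-zero section of $N_{\Lambda/A}$ vanishes on $\Lambda\cap\Pi$.
\end{enumerate}
\end{Lem}
\begin{proof} Let $m$ be minimal with $4^m\geq 36k^3$. In $E[2^m]$, choose distinct points $y_1,\ldots,y_k$ with non-zero sum, and choose $z_1,\ldots,z_k$ so that the $2k$ points $\pm z_j$ are distinct. Then $H^0(L)$ has a basis $\vartheta_1,\ldots,\vartheta_k$ with $\vartheta_i(y_j)\neq0$ if and only if $i=j$. The remaining zero of $\vartheta_i$ is $y_i-\sum_j y_j$. So at a point other than the $y_j$, at most one $\vartheta_i$ vanishes.

Consider the sequences $I=(I_1,\ldots,I_k)$ of subsets of $\{1,\ldots,k\}$ of size $k/2$ with $I_1\cap I_2=I_3\cap I_4=\emptyset$. Their number is between $2^{k(k-4)/2}$ and $2^{k^2}$. Given $I$, let $s_i\in H^0(L)$ have zeros $\pm z_j$ for $j\in I_i$. Let $U_I$ be the span of the sections $\vartheta_i(y)s_i(z)$. At every $z$, at least two of the $s_i$ are non-zero, so the base points of $U_I$ lie on the fibers $y=y_i$. On such a fiber, a general element of $U_I$ restricts to a non-zero multiple of $s_i$, which has simple zeros. By Bertini's theorem, the general element of $U_I$ defines a smooth curve.

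Since $s_i(0)\neq0$, restriction to $z=0$ is an isomorphism $U_I\to H^0(L)$. Let $F_{I,\phi}$ be the preimage of $\phi$. Call $\phi$ {\em good for $I$} if $F_{I,\phi}$ defines a smooth curve and $\phi$ has simple zeros, none of which is a $y_i$. The discriminants of $|L\boxtimes L|$ and $|L|$ are hypersurfaces of degrees $6k^2$ and $2k$. Hence the $\phi$ which are not good for $I$ lie on a hypersurface of degree $\leq 9k^2$ in $|L|$.

Now pick $y'_1,\ldots,y'_{k-1}\in E[2^m]$ at random, and let $\phi$ have these zeros together with $y'_k=-\sum_{j<k} y'_j$. The surjection $E^{k-1}\to|L|$ pulls back $\cO(1)$ to a bundle of degree $2$ in each variable. By the Schwartz-Zippel argument, $\phi$ fails to be good for a given $I$ with probability at most $18k^3/4^m\leq1/2$. So we may fix one such $\phi$ which is good for at least half of the $I$.

These $I$ give distinct smooth curves $F_{I,\phi}=0$. A translation by $(0,c)$ can carry one of them to another only if $c$ is a difference of two of the points $\pm z_j$. Keeping one curve in each translation class, we obtain a set $\cP$ with
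\[ |\cP|\geq 2^{k(k-4)/2}/8k^2\geq 2^{k^2/4}. \]

Let $\Pi$ consist of the points $(y_i,\pm z_j)$ and $(y'_j,0)$. Consider a first order deformation of $\Lambda=\{F_{I,\phi}=0\}\in\cP$ whose normal field vanishes on $\Lambda\cap\Pi$. It does not move the intersections of $\Lambda$ with $y=y_i$ and with $z=0$. Hence it does not deform the line bundle $\cO(\Lambda)$, and it is given by some $G\in H^0(L\boxtimes L)$. Moreover, $G(y,0)$ is a multiple of $\phi$, so after subtracting a multiple of $F_{I,\phi}$ we may assume that $G(y,0)=0$. Then $G(y_i,z)$ is a multiple of $s_i$ which vanishes at $z=0$, so it is zero. As this holds for all $i$, we get $G=0$.
\end{proof}

\subsection*{Distinct sums}
\noindent The next lemma encodes a sequence of $k$ curves of $\cP$ in a single point of $E$.

\begin{Lem}\label{sums} There are $m'=O(k^2)$ and $t,u\in E[2^{m'}]$ such that the points $u_h=u+ht$, for $1\leq h\leq k$, have the following properties.
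\begin{enumerate}[label=(\alph*)]
\item The $2k$ points $\pm u_h$ are distinct and lie outside $E[2^m]$. Every $\Lambda\in\cP$ meets each fiber $y=u_h$ transversally.
\item\label{determine} If $\Lambda_h\in\cP$ and $(u_h,v_h)\in\Lambda_h$ for $1\leq h\leq k$, then the sum $v_1+\dots+v_k$ determines the sequence $(\Lambda_1,\ldots,\Lambda_k)$.
\end{enumerate}
\end{Lem}
\begin{proof} Each $\Lambda\in\cP$ is irreducible of genus $k^2+1$. So the branch locus $B_\Lambda$ of $y:\Lambda\to E$ is non-empty and has at most $2k^2$ points. We require that
\begin{equation}\label{disjoint} ht\notin B_\Lambda-B_{\Lambda'}\qquad\text{for all }\Lambda,\Lambda'\in\cP\text{ and }0<|h|<k. \end{equation}
This excludes only $2^{O(k^2)}$ points, so we can find such a $t\in E[2^{m_1}]$ with $m\leq m_1=O(k^2)$. Set $k_1=k_0(E[2^{m_1}])$.

Let $(\Lambda_h)$ and $(\Lambda'_h)$ be distinct sequences, and consider the curve
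\[ \mathcal C=\{(\eta,v_1,v'_1,\ldots,v_k,v'_k)\ :\ (\eta+ht,v_h)\in\Lambda_h,\ (\eta+ht,v'_h)\in\Lambda'_h\}\subset E^{2k+1}. \]
We claim that the map $\sigma=\sum_h(v_h-v_h'):\mathcal C\to E$ is non-constant on every component. Suppose that it is constant on the normalization $\mathcal C'$ of a component. Write $d\eta$, $dv_h$, $dv_h'$ for the pull-backs to $\mathcal C'$ of an invariant differential on $E$. The functions
\[ g_h=(dv_h-dv'_h)/d\eta \]
have sum zero. The poles of $g_h$ lie over $\eta\in(B_{\Lambda_h}\cup B_{\Lambda'_h})-ht$, and these sets are pairwise disjoint by (\ref{disjoint}). So each $g_h$ is constant. On a curve of $|L\boxtimes L|$, the $z$-coordinates of the points in a fiber of $y$ sum to zero. Hence $dv_h$ and $dv_h'$ have trace zero under $\eta$, which forces $g_h=0$. Thus $v_h-v_h'$ is constant, and $\Lambda_h=\Lambda_h'$ for all $h$ by Lemma \ref{pool}. This contradiction proves the claim.

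Each of the maps $v_h,v_h':\mathcal C\to E$ has total degree $k^{2k}$. The degree is a positive semidefinite quadratic form, so $\sigma$ has total degree at most $(2k)^2k^{2k}\leq k^{3k}$. Therefore $\eta(\sigma^{-1}(0))$ is a Galois stable set over $k_1$ with at most $k^{3k}$ points. It follows that \ref{determine} holds as soon as $[k_1(u):k_1]>k^{3k}$. The same condition gives (a). Indeed, $u_h\neq u_{h'}$ for $h\neq h'$ by (\ref{disjoint}), and every other failure of (a) puts $u$ in a Galois stable set of at most $k^{3k}$ points.

Finally, since $j(E)$ is transcendental, the image of Galois on the $2$-adic Tate module of $E$ is open. So a point of exact order $2^{m'}$ has degree $\gg4^{m'}$ over $k_0$. As $[k_1:k_0]\leq16^{m_1}$, a suitable $u$ exists with $m'=O(k^2)$.
\end{proof}

\subsection*{Independent points}
\noindent We now turn distinct constants into independent points of $E'$. Fix distinct $b,b'\in\cit\setminus\{0,1\}$. For $\alpha\in\cit$, set
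\[ x_\alpha=b+\alpha(b'\lambda-b),\qquad f_\alpha=x_\alpha(x_\alpha-1)(x_\alpha-\lambda),\qquad P_\alpha=(x_\alpha,\sqrt{f_\alpha})\in E'(\overline K). \]
Let $R_\alpha$ be the set of roots of $f_\alpha\in\cit[\lambda]$. The roots of the three factors are distinct non-constant M\"obius functions of $\alpha$.

\begin{Lem}\label{kummer} There is a finite set $Z\subset\cit$, depending only on $b$ and $b'$, with the following property. Let $\Sigma\subset\pit^1(\cit)$ be a finite set containing $0,1,\infty$, and let $\Omega$ be the maximal extension of $K$ unramified outside $\Sigma$. Let $\alpha_1,\ldots,\alpha_N\in\cit\setminus Z$ be such that $\Sigma,R_{\alpha_1},\ldots,R_{\alpha_N}$ are pairwise disjoint, and set
\[ K_0=\Omega\big(\sqrt{f_{\alpha_1}},\ldots,\sqrt{f_{\alpha_N}}\big). \]
Then $P_{\alpha_1},\ldots,P_{\alpha_N}$ are linearly independent in $E'(K_0)/\ell$ for every prime $\ell$.
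\end{Lem}
\begin{proof} Let $\mathcal E$ be the total space of the Legendre family over $\pit^1\setminus\{0,1,\infty\}$. We view $\alpha=(x-b)/(b'\lambda-b)$ as a rational function on $\mathcal E$. Its general fiber is an irreducible curve with function field $K(\sqrt{f_\alpha})$. Choose a dense open set $U\subset\mathcal E$ and a finite set $Z$ so that $\alpha:U\to\cit\setminus Z$ is a topological fiber bundle with such fibers, and so that $|R_\alpha|=3$ for $\alpha\notin Z$.

The cover $[\ell]:\mathcal E\to\mathcal E$ has monodromy group $(\zit/\ell)^2\rtimes SL_2(\zit/\ell)$, and so does its restriction to $U$. The monodromy along a fiber of $\alpha$ is a normal subgroup of this group. It is non-trivial, because its image in $SL_2(\zit/\ell)$ has index at most $2$. A non-trivial normal subgroup of a transitive permutation group has no fixed point. Hence
\begin{equation}\label{nondiv} P_\alpha\notin\ell E'\big(K(\sqrt{f_\alpha})\big)\qquad\text{for all }\alpha\notin Z\text{ and all }\ell. \end{equation}

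Write $x_j,f_j,P_j$ for the objects attached to $\alpha_j$, and suppose that $\sum c_jP_j=\ell R$ with $R\in E'(K_0)$. By disjointness of ramification, $\Gal(K_0/K)=\Gal(\Omega/K)\times(\zit/2)^N$. Let $\tau_j$ be the central involution which fixes $\Omega$ and changes the sign of $\sqrt{f_j}$ only.

Suppose that $\ell$ is odd and $\ell\nmid c_j$. From $2c_jP_j=\ell(R-\tau_jR)$ we obtain $Q\in E'(K_0)$ with $\ell Q=P_j$ and $\tau_jQ=-Q$. Such a $Q$ is unique, since $\tau_j$ fixes $E'[\ell]\subset E'(\Omega)$. As $\tau_j$ is central, $Q$ is then fixed by $\Gal(K_0/K(\sqrt{f_j}))$. This contradicts (\ref{nondiv}).

If $\ell=2$, we apply the $2$-descent homomorphism $E'(K_0)\to K_0^\times/K_0^{\times2}$ given by $x$. It shows that $\prod_j x_j^{c_j}f_j^{e_j}$ is a square in $\Omega$ for some integers $e_j$. This function therefore has even order at every point outside $\Sigma$. The root of $x_j-1$ shows that $e_j$ is even, and then the root of $x_j$ shows that $c_j$ is even.
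\end{proof}

\section{Application}
\noindent We retain the notation of the previous section and work on
\[ X_0=E'\times E\times E, \]
with coordinates $(w,y,z)$. We call $w$ the {\em level} of a point. The {\em pin} at $(y,z)$ is the line $E'\times\{(y,z)\}$, and the {\em post} at $(w,y)$ is the line $\{(w,y)\}\times E$. Lines at a constant level will be called horizontal, vertical, diagonal or antidiagonal according as $z$, $y$, $y-z$ or $y+z$ is constant on them.

Fix $q,q',q''\in E[4]\setminus E[2]$ with distinct images under $x$, and take $b=x(q)$ and $b'=x(q')$. Consider the affine functions
\[ \mu_1(x)=x,\qquad \mu_2(x)=\lambda x,\qquad \mu_3(x)=b+\frac{x-b}{b'-b}\,(b'\lambda-b). \]
Let $\Gamma_i$ be the normalization of the curve $x(w)=\mu_i(x(y))$ in the surface $z=0$. It is a connected $(\zit/2)^2$-cover of $\pit^1$ of genus $5-r$, where $r$ is the number of branch points which $\mu_i$ matches. So $\Gamma_1$ and $\Gamma_2$ have genus $2$, and $\Gamma_3$ has genus at most $4$. Over a matched branch point the image of $\Gamma_i$ has an ordinary node, and elsewhere it is smooth. In particular, $\Gamma_i$ is immersed and has two transverse branches through the origin.

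If $y\in E(\cit)\setminus E[2]$, then $\mu_i(x(y))\notin\{0,1,\lambda,\infty\}$. So $\Gamma_i$ meets the pin at $(y,0)$ transversally in two points. For $\Gamma_3$, their levels are
\begin{equation}\label{levels} \pm P_{\alpha(y)},\qquad\text{where }\ \alpha(y)=\frac{x(y)-b}{b'-b}. \end{equation}
Note also that $\Gamma_3$ passes through the points of $\Gamma_1$ over $y=\pm q$ and through the points of $\Gamma_2$ over $y=\pm q'$.

\subsection*{Construction of the curves}
\noindent For each sequence $(\Lambda_1,\ldots,\Lambda_k)\in\cP^k$, choose points $(u_h,v_h)\in\Lambda_h$ and set $v=\sum v_h$. By Lemma \ref{sums}, we get at least $2^{k^3/4}$ distinct points $v\in E(\cit)$. Given one of them, we construct a rigid curve $C_v\to X_0$. We discard the $O(k)$ values of $v$ for which $v\in E[4]$ or $P_{\alpha(v)}$ is one of the levels used in Steps 1--3.

Until Step 5, we allow several nodes to fall on the same point of a line. They will be separated by passing to covers, which affects neither of the rules in Corollary \ref{rules}.

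\smallskip
\noindent{\em Step 1: arithmetic at level $0$.} Start with the horizontal and vertical axes at level $0$, joined at the origin. This curve has arithmetic genus $2$ and normal bundle $\omega\oplus\cO$, and it is rigid. Rule \ref{R1} allows the following two moves:
\begin{itemize}
\item attach a pin to two non-parallel lines at level $0$, at any point of their intersection;
\item attach a line at level $0$ to a pin through which it passes and to an axis not parallel to it.
\end{itemize}
Say that $y\in E(\cit)$ is {\em marked} once there is a pin at $(y,0)$. The origin is marked in one move. An antidiagonal takes us between $(y,0)$ and $(0,y)$. Hence, if $y$ and $z$ are marked, we can place a pin at $(y,z)$ in a bounded number of moves, and conversely. The antidiagonal through $(y,z)$ then marks $y+z$. Likewise, the antidiagonal through $(y,0)$ meets the diagonal through the origin in the points $(y',y')$ with $2y'=y$, so we can mark any half of $y$. In particular, any point of $E[2^r]$ can be marked in $O(r)$ moves.

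We mark $q,q',q''$ and their negatives, the $O(k)$ coordinates of the points of $\Pi$, and the points $t,u,u_1,\ldots,u_k$. We also place a pin at every point of $\Pi$. This takes $O(k^2)$ moves.

\smallskip
\noindent{\em Step 2: the curves $\Gamma_i$.} For $i=1,2$, attach $\Gamma_i$ to the vertical axis at both of its points over the origin, and to the pin at $(q'',0)$ at one point. The sections of the normal bundle of $\Gamma_i$ in the surface $z=0$ are given by translations. A non-zero translation cannot be tangent to both branches at the origin, so \ref{R2} applies. If $y\notin E[2]$ is marked and $(w,y)$ lies on $\Gamma_i$, then \ref{R1} now lets us attach the post at $(w,y)$ to $\Gamma_i$ and to the pin at $(y,0)$.

Attach in this way the posts at the four points of $\Gamma_1$ over $\pm q$ and at the four points of $\Gamma_2$ over $\pm q'$. These posts and the vertical axis meet $\Gamma_3$ in ten points, while $\deg\omega_{\Gamma_3}\leq6$. So we can attach $\Gamma_3$ by \ref{R2}, using a subset of these points and the pin at $(q'',0)$.

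\smallskip
\noindent{\em Step 3: the curves $\Lambda_h$.} For each $h$, fix a point $(w_h,u_h)$ of $\Gamma_1$, independently of $v$, and attach the post there. The levels $w_h$ are distinct and non-zero, by Lemma \ref{sums}. Attach the curve $\{w_h\}\times\Lambda_h$ by \ref{R2}, using pins at points of $\Lambda_h\cap\Pi$ and the post at $(w_h,u_h)$. This is possible by Lemma \ref{pool}\ref{kill}. The post meets this curve transversally in $k$ points, none of which lies over $\Pi$, and we use one with $z\neq v_h$.

Next, attach the pin at $(u_h,v_h)$ to $\{w_h\}\times\Lambda_h$ and to a vertical line $y=u_h$ at level $0$, by \ref{R1}. In $O(k)$ moves, we now mark all the $v_h$ and their sum $v$, and we draw the vertical line $y=v$ at level $0$.

\smallskip
\noindent{\em Step 4: the last diagonal.} Attach the horizontal line $z=0$ at level $w_1$ to the post at $(w_1,u_1)$ and to the pin at the origin. Attach two new pins, at $(0,0)$ and $(v,0)$, each to this horizontal line and to the corresponding vertical line at level $0$. Let $P=P_{\alpha(v)}$. By (\ref{levels}), we can attach the post at $(P,v)$ to $\Gamma_3$ and to the new pin at $(v,0)$. Finally, attach $\{P\}\times\Delta$ to this post and to the new pin at $(0,0)$, where $\Delta\subset A$ is the diagonal. Each of these operations is an instance of \ref{R1}.

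\smallskip
\noindent{\em Step 5: covers.} On the $\Gamma_i$ and the $\Lambda_h$, the nodes are at distinct points. The same is true on $\{P\}\times\Delta$ and on the two new pins of Step 4. We leave these components as they are. We replace every other line by a connected \'etale cover whose degree is at least the largest number of nodes at a single point of it, and we lift the nodes to distinct points. The curves of Step 3 lie at distinct levels, so they contribute at most one node at any point of a pin. All the other nodes number $O(k^2)$. Hence the covering degrees can be chosen with sum $O(k^2)$.

Since $\operatorname{Hom}(E',E)=0$, the class of every component is a combination of the classes of the three factors of $X_0$, except for the diagonals and antidiagonals. The sum of a diagonal and an antidiagonal is also such a combination. We increase the degree of one of these lines at level $0$ so that the two kinds balance. Then, for a fixed product polarization $\theta$, we increase the degrees of the two axes and of one pin from Step 1 so that the total class is proportional to $\theta^2$.

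\smallskip
The result is a rigid curve $C_v\to X_0$ whose class is proportional to $\theta^2$. The $k$ curves $\Lambda_h$ have degree $O(k)$ each, so
\begin{equation}\label{degree} \deg C_v=O(k^2). \end{equation}

\subsection*{Proof that the curves are independent}
\noindent The points of the $\Gamma_i$ used in Steps 2 and 3 belong to a set of $O(k)$ points which does not depend on $v$. Each is defined over an extension of $K$ ramified at a bounded number of places. Let $\Sigma$ consist of these places together with $0,1,\infty$, so that $|\Sigma|=O(k)$, and let $\Omega$ be as in Lemma \ref{kummer}. The levels of all these points lie in $E'(\Omega)$. This group is divisible and contains all torsion points, because $E'$ has good reduction outside $\Sigma$. So the covers of pins in Step 5, and the nodes on them, are defined over $\Omega$. The pins with a node at level $P$ were not covered. It follows that $C_v$, with all its components, is defined over $\Omega(\sqrt{f_{\alpha(v)}})$.

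The map $v\mapsto\alpha(v)$ is at most two-to-one, and a given point of $\pit^1$ lies in $R_\alpha$ for at most three values $\alpha\notin Z$. So, for large $k$, we can select greedily a set $\mathcal V$ of our points $v$ with
\begin{equation}\label{number} |\mathcal V|\geq 2^{k^3/5} \end{equation}
such that the numbers $\alpha(v)$, $v\in\mathcal V$, satisfy the hypotheses of Lemma \ref{kummer}. Let $K_0$ be the field in that lemma.

\begin{Prop}\label{indep} For every prime $\ell$, the classes $a(C_v)$, $v\in\mathcal V$, are linearly independent in $H^1(K_0,M_\ell)$.
\end{Prop}
\begin{proof} We compute (\ref{trace}) on each component. On the pins, the posts and the $\Gamma_i$, one of the coordinates $y,z$ is a constant point of the divisible group $E(\cit)$. So $\kappa_2$ or $\kappa_3$ pulls back to zero, and these components contribute nothing.

Any other component $\Gamma$ lies at a constant level $w$ and contributes
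\[ \kappa(w)\otimes\Tr_\Gamma(\kappa_2\cup\kappa_3), \]
where $\kappa:E'(K_0)/\ell\hookrightarrow H^1(K_0,E'[\ell])$ is the Kummer map. The first factor vanishes at level $0$. The second is the K\"unneth component in $H^1\otimes H^1$ of the class of $\Gamma$ in $A$. It vanishes for the $\Lambda_h$ and for horizontal lines. Only $\{P\}\times\Delta$ remains, and so
\[ a(C_v)=\kappa(P_{\alpha(v)})\otimes\delta, \]
where $\delta\in E[\ell]\otimes E[\ell](-1)$ is the non-zero element defined by $\Delta$. The Galois group of $K_0$ acts trivially on $E[\ell]\otimes E[\ell](-1)$, so the result follows from Lemma \ref{kummer}.
\end{proof}

\subsection*{Proof of Theorem \ref{main}\ref{lower}}
\noindent Let $E_s$ be the Legendre curve with parameter $\lambda_0+s$, and consider $\X=E'\times E\times E_s$ over $K_0[[s]]$. By Lemma \ref{deform}, each $C_v$ extends to a stable map over $K_0[[s]]$. Let $\gamma_v$ be the image cycle of its generic fiber, which is defined over $F=K_0((s))$.

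The trace (\ref{trace}) is defined for flat proper families of curves and commutes with base change. So $a(\gamma_v)$ is the image of $a(C_v)$ under
\[ H^1(K_0,M_\ell)\cong H^1(K_0[[s]],M_\ell)\hookrightarrow H^1(F,M_\ell). \]
The $j$-invariants of $E'$, $E$ and $E_s$ are algebraically independent over $\qit$. Hence Propositions \ref{criterion} and \ref{indep} show that
\begin{equation}\label{final} \text{the $\gamma_v$, $v\in\mathcal V$, are independent in }\big(CH^2(\X_{\overline F})/\text{torsion}\big)/\ell\text{ for all }\ell. \end{equation}
There is an isomorphism $\overline F\cong\cit$ which identifies $\X_{\overline F}$ with $E_1\times E_2\times E_3$. By (\ref{degree}), the $\gamma_v$ have degree at most $c_1k^2$ for a constant $c_1$. Taking the largest even $k$ with $c_1k^2\leq D$ and using (\ref{number}), we obtain the case $n=3$.

For general $n$ and $d$, we use the cycles
\[ \gamma_v\times\underbrace{0\times\dots\times0}_{d-2\text{ times}}\times E_{d+2}\times\dots\times E_n, \]
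which again have degree $O(k^2)$. Restricting to the origin in the last $n-d-1$ factors and then projecting to the first three recovers $\gamma_v$. So these cycles are independent modulo every prime. \qed

\section{The upper bound}
\noindent In this section $X\subset\pit^M$ is any smooth complex projective variety. We may assume that $n=\dim X\geq2$ and $M\geq 3$. Implied constants depend only on $X$ and its embedding. Call two effective $1$-cycles {\em equivalent} if they lie in the same connected component of the Chow variety of $X$. We first show that curves of large genus break, and then we count the curves of small genus.

\subsection*{Breaking curves}
\begin{Lem}\label{surface} An irreducible curve $C\subset X$ of degree $d$ lies on a surface which is cut out in $X$ by $n-2$ forms of degree $e=\lceil\sqrt{6d}\,\rceil$ and is smooth at the general point of $C$.
\end{Lem}
\begin{proof} Let $I$ be the space of forms of degree $e$ vanishing on $C$. Consider a linear projection $\rho:\pit^M\dashrightarrow\pit^3$ defined at the general point of $C$. Since $\binom{e+3}{3}>ed+1$, the image of $C$ lies on a surface of degree $\leq e$. Take one of minimal degree. It is smooth at the general point of $\rho(C)$, since otherwise a partial derivative would define such a surface of smaller degree. Pulling back its equation and multiplying by forms of the complementary degree gives elements of $I$.

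Any threefold in $\pit^M$ dominates $\pit^3$ under a general $\rho$. So the base locus of $I$ has dimension $\leq2$. Similarly, at a general point $p\in C$, the differentials of the forms in $I$ cut out a subspace of $T_p\pit^M$ of dimension $\leq2$. Otherwise some $d\rho$ would be surjective on this subspace for general $p$, contradicting the smoothness just noted. Hence $n-2$ general elements of $I$ have the required properties.
\end{proof}

\begin{Prop}\label{break} There is a constant $c_2$ such that every irreducible curve $C\subset X$ of degree $d$ and geometric genus $g>c_2d^{3/2}$ is equivalent to a cycle whose components all have degree $<d$.
\end{Prop}
\begin{proof} Let $S$ be the minimal resolution of the normalization of the component through $C$ of the surface in Lemma \ref{surface}. Let $C'\subset S$ be the strict transform of $C$, and let $H$ be the hyperplane class. By adjunction, $K_S$ is numerically the pull-back of $K_X+(n-2)eH$ minus an effective $\qit$-divisor. This divisor comes from the conductor and from the exceptional curves, so it does not contain $C'$. Hence $K_S\cdot C'\leq O(d^{3/2})$.

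The Hilbert scheme of divisors on $S$ is projective, and it has a component $T$ through $C'$ with
\[ \dim T\geq\chi(N_{C'/S})=p_a(C')-1-K_S\cdot C'\geq g-1-K_S\cdot C'. \]
For a suitable $c_2$, this is at least $d+2$. A complete positive-dimensional family of distinct divisors covers $S$, and passing through a point imposes one equation. So some member of $T$ passes through any $d+2$ given points.

Let $H'\subset S$ be the preimage of a general hyperplane, which is an irreducible curve. Choose $d+1$ points on $H'$, and one more point which lies neither on $H'$ nor on a curve contracted in $X$. Since $C'\cdot H'=d$, a member of $T$ through these points contains $H'$. It also contains another curve which is not contracted. Its push-forward to $X$ is the desired cycle.
\end{proof}

\subsection*{Counting curves of small genus}
\noindent We use the following three facts.
\begin{enumerate}[label=(\roman*)]
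\item\label{severi} The irreducible nodal plane curves of degree $e$ and genus $g$ form an irreducible variety of dimension $3e+g-1$ \cite{H}, whose closure has degree at most $e^{5(e+g)}(3e+g)!$. Indeed, by \cite{FM} Theorem 1.6, this degree is a sum over floor diagrams. These are graphs with $e$ ordered vertices and $e+g-1$ edges of weights $<e$, so there are at most $e^{3(e+g)}$ of them. Each is counted with the product of the squares of its weights, times a number of markings which is at most $(3e+g-1)!$.
\item\label{sat} For a nodal plane curve $F=0$ of degree $e$, the Jacobian ideal of $F$ agrees with the ideal of the nodes in all degrees $\geq3e-5$ \cite{Di}.
\item\label{bezout} The intersection of an affine variety $\Y$ with any set of hypersurfaces of degree $\leq\delta$ has at most $\deg\Y\cdot\delta^{\dim\Y}$ irreducible components (\cite{HS} Proposition 2.3).
\end{enumerate}

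\begin{Prop}\label{count} Let $G\geq 2$ and $d,g\leq G$. The irreducible curves in $X$ of degree $d$ and geometric genus $g$ lie in at most $\exp(O(G\log G))$ equivalence classes.
\end{Prop}
\begin{proof} Set $e=3G$. Let $\mathcal S$ be the variety of ternary forms $F$ of degree $e$, monic in the last variable, which define an irreducible nodal curve of genus $g$. Let $C_F$ be the normalization of this curve. The forms of degree $e-2$ through the nodes make up the space $A_F=H^0(C_F,\omega(1))$, of dimension $r=g+e-1$. Let $\Y$ be the vector bundle over $\mathcal S$ with fibers $A_F^{M+1}$, embedded in affine space by the coefficients of the forms. Then $\dim\Y=O(G)$.

By \ref{sat}, a form lies in $A_F$ if and only if its products with all forms of degree $2e$ lie in the Jacobian ideal of $F$. This is a problem in linear algebra of size $G^{O(1)}$, with coefficients of degree $\leq 1$ in $F$. By Cramer's rule, over a dense open subset of $\mathcal S$ the space $A_F$ has a basis whose coefficients are polynomials in $F$ of degree $G^{O(1)}$. So $\Y$ is dominated by $\mathcal S\times\mathbb A^{r(M+1)}$ through a polynomial map of degree $G^{O(1)}$. By \ref{severi} and B\'ezout's theorem,
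\[ \deg\overline{\Y}\leq\exp(O(G\log G)). \]

A point $(F,G_0,\ldots,G_M)$ of $\Y$ off the zero section defines a map $C_F\to\pit^M$. Let $\mathcal Z$ be the set of such points for which the reduced image of this map lies in $X$ and is a point or a curve of degree $\leq d$. The first condition says that $F$ divides $Q(G_0,\ldots,G_M)$ for a fixed set of equations $Q$ of $X$. The second says that, for any three linear combinations of the $G_i$, the monomials of degree $d$ in them are linearly dependent modulo $F$. Since $F$ is monic, division with remainder turns both conditions into polynomial equations of degree $G^{O(1)}$. By \ref{bezout}, $\mathcal Z$ has at most $\exp(O(G\log G))$ irreducible components.

Now let $C\subset X$ be irreducible of degree $d$ and geometric genus $g$. Since $e\geq2g+1$, its normalization is some $C_F$. Since $2g-2+e-d\geq g$, the pull-back of $\cO_{\pit^M}(1)$ to $C_F$ embeds in $\omega(1)$. So $C$ is the image of the map defined by a point of $\mathcal Z$. Choose a component of $\mathcal Z$ through this point. The images of the general maps in this component are equivalent to each other and have degree $\leq d$. They specialize to a cycle which contains $C$, and by degree this cycle is $C$ itself. Thus the component determines the equivalence class of $C$.
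\end{proof}

\subsection*{Proof of Theorems \ref{chow} and \ref{main}\ref{upper}}
\noindent By Proposition \ref{break} and induction on the degree, every effective $1$-cycle of degree $\leq D$ is equivalent to a sum of irreducible curves $C_i$ of degrees $d_i$ and geometric genera $\leq c_2d_i^{3/2}$. There are at most $2^D$ possible sequences $(d_i)$. For each of them, Proposition \ref{count} leaves at most
\[ \prod_i\exp\big(O(d_i^{3/2}\log D)\big)\leq\exp\big(O(D^{3/2}\log D)\big) \]
possibilities for the classes of the $C_i$. This proves Theorem \ref{chow}. Equivalent cycles are algebraically equivalent, and so they are equal modulo $\ell$. This gives Theorem \ref{main}\ref{upper}. \qed

\subsection*{Proof of Corollary \ref{cor}}
\noindent For (a), the upper bound is Theorem \ref{chow}. Since algebraically trivial cycles form a divisible group, a cycle which is torsion modulo algebraic equivalence is divisible modulo torsion. So (\ref{final}) shows that the $\gamma_v$ are linearly independent modulo algebraic equivalence. This gives the lower bound.

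For (b), let $k'\subset\cit$ be the algebraic closure of $\qit(j(E_1),j(E_2),j(E_3))$, and let $X'$ be $E_1\times E_2\times E_3$ over $k'$. Moving the $\gamma_v$ in the Chow variety, we may assume that they are defined over $k'$. Since $j(E_4)\notin k'$, Theorem 0.2 of \cite{S2} says that the external product
\[ CH^2(X')\otimes CH^1(E_4)_{\rm tors}\to CH^3(X'_\cit\times E_4) \]
is injective. Let $p\in E_4(\cit)$ have order $\ell$. By (\ref{final}), the $\ell$-torsion cycles $\gamma_v\times p-\gamma_v\times0$ are linearly independent. We pass to larger $n$ and $d$ by taking products as before.

For (c), choose the polarization $\theta$ in Step 5 to have the given type. Apply Lemma \ref{deform} to the universal family over a fine moduli space $S$ of Abelian threefolds with such a polarization and a level structure; the point $o$ given by $X_0$ is rational over $K_0$. The curves $C_v$ extend over $\widehat\cO_{S,o}$, and we may take the $\gamma_v$ to be their restrictions along the arc $E'\times E\times E_s$. The specialization homomorphism on the Chow groups of geometric fibers (\cite{F} \S20.3) carries the cycles on the generic Abelian threefold to the $\gamma_v$. Hence they too are independent modulo every prime. The upper bound again follows from Theorem \ref{chow}. \qed

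\end{document}
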